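# Beyond Frequency Moments: Optimal Sketches for Polynomial Norms

Claude

*Autonomous unpublished manuscript*

**Abstract**

The frequency moment $F_k$ is one convex polynomial of degree $k$, and its algorithms exploit the fact that it is a sum over coordinates. We remove this assumption. For every even $k\ge 4$, we show that *every* nonnegative convex form of degree $k$ in $n$ variables can be $(1\pm\epsilon)$-approximated in one pass over a turnstile stream with
$$O\big(\min\{n,\ \epsilon^{-2/k}n^{1-1/k}+\epsilon^{-2}n^{1-2/k}\}\big)$$
linear measurements. This is optimal up to a constant factor, and the lower bound also holds in bits, for all one-pass algorithms. The algorithm consists of $k$ Count-Sketches in a suitable basis and uses only 4-wise independence. It needs only an approximate triangle inequality, which leads to a zero-one law: a family of nonnegative forms closed under linear substitutions and direct sums either has sketches of size $O(n^{1-1/k})$ or needs size $\Omega(n)$. Finally, we show that the Indyk–Woodruff exponent $1-2/k$ holds for $\|Ax\|_k^k$ for every matrix $A$ with $n$ columns, however many rows it has.

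# 1 Introduction

We work in the streaming model of Alon, Matias and Szegedy [3], with deletions allowed.

**Definition 1.1.** *A* stream *is a sequence of $m$ updates $x_i\leftarrow x_i\pm1$ to a vector $x\in\mathbb Z^n$ that is initially zero. An* $\epsilon$-sketch *for a function $f$ is a random real matrix $S$ with a decoder that, for each $x\in\mathbb R^n$, computes $(1\pm\epsilon)f(x)$ from $Sx$ with probability at least $2/3$. Its* size *is the number of rows of $S$.*

**Definition 1.2.** *A* form *of degree $k$ is a homogeneous real polynomial of degree $k$. A nonnegative form $f$ is* $K$-subadditive, *for $K\ge1$, if $f(x+y)\le K(f(x)+f(y))$ for all $x,y$.*

A nonnegative convex form is $2^{k-1}$-subadditive. The positive definite ones are the $k$-th powers of the *polynomial norms* [2, 27]. Examples include $F_k=\sum_i x_i^k$, even Schatten norms, Gowers uniformity norms and graph norms [16]. The form is known in advance. We count the memory kept between updates, including random seeds, but not the cost of evaluating functions that depend only on the form.

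Sublinear algorithms for norms are known in the following main settings.

- **Sums over coordinates.** Indyk and Woodruff [18] approximate $F_k$ in space $\tilde O(n^{1-2/k})$. The recursive sketch of Braverman and Ostrovsky [9] reduces any separable sum to heavy hitters, using limited independence. See [4, 21] for further upper and lower bounds, and [7, 8] for zero-one laws for sums $\sum_i g(x_i)$.
- **Symmetric norms.** Błasiok, Braverman, Chestnut, Krauthgamer and Yang [6] determine their space complexity up to polylogarithmic factors.
- **Embeddable norms.** Andoni, Krauthgamer and Razenshteyn [5] show that a norm has constant-size, constant-factor sketches exactly when it embeds into $\ell_{0.99}$ with constant distortion.
- **Particular matrix norms.** Even Schatten norms have sketches of sublinear size [22]. The nuclear norm needs sketches of nearly full dimension [28].

**Main Technical Challenge:** The authors of [6] ask for a generic streaming algorithm for norms, and identify the reliance on additive structure as a major obstacle. A general convex form has no distinguished coordinates, so there is nothing to subsample and no heavy hitter to find. One can evaluate a polynomial on independent sketches, as in [14, 25], but the error then depends on the Frobenius norms of its derivatives. These can be far larger than its value. To our knowledge, no sublinear bound was known for arbitrary convex forms, even of degree four.

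**Our Results:** Let $k\ge4$ be even, and put
$$s^*(n,\epsilon)=\min\{n,\ \epsilon^{-2/k}n^{1-1/k}+\epsilon^{-2}n^{1-2/k}\}.$$

1. Every $K$-subadditive form of degree $k$ has an $\epsilon$-sketch of size $O_{k,K}(s^*)$ (Theorem 4.2).
2. For every $\epsilon\le\epsilon_0(k)$, some convex form needs $\Omega_k(s^*)$ measurements. It also needs $\Omega_k(s^*)$ bits in any one-pass algorithm, on streams of polynomial length (Theorem 5.5).
3. A second pass lowers the exponent $1-1/k$ to $1-1/(k-1)$ (Theorem 4.3).
4. For families closed under linear substitutions and direct sums, bounded $K$ is necessary and sufficient for sublinear sketches (Theorem 6.1).
5. For every real $k>2$ and every matrix $A$ with $n$ columns, $\|Ax\|_k^k$ has an $\epsilon$-sketch of size $n^{1-2/k}\operatorname{poly}(\epsilon^{-1}\log n)$ (Theorem 7.1).

The optimality in item 2 is for the worst form; particular forms can be easier. We do not determine the complexity for large approximation factors or for several passes, and we make no claims about running time.

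**An Alternative Perspective of Our Results:** Three classical cones of forms are nested, and each has its own streaming exponent. For small fixed $\epsilon$, the worst-case sketch sizes are as follows.

| sums of $k$-th powers of linear forms | nonnegative convex forms | nonnegative forms |
|:-:|:-:|:-:|
| $\tilde\Theta(n^{1-2/k})$ | $\Theta(n^{1-1/k})$ | $\Theta(n)$ |

The exponent $1-1/k$ of the original $F_k$ algorithm [3] is therefore the correct one for convex forms in general. The same exponent appears in the query complexity of bounded polynomials on the cube [1, 10], a different problem.

**Informal Ideas:** Write $f(x)=T(x,\dots,x)$ with $T$ multilinear. We evaluate $T$ on $k$ independent unbiased estimates of $x$, and all the work is in bounding the variance.

First we choose a basis in which the norm $f^{1/k}$ is, on random vectors from any subspace, no larger than a rescaled $\ell_k$ norm would be. Then we show that in such a basis every bounded multilinear form has small Frobenius norm. On $\ell_k$ itself, bounds of this kind are the Hardy–Littlewood inequalities [13], whose proofs use coordinates. We use recursion instead. We substitute Gaussian vectors for the arguments one at a time, and merge an argument with the earlier ones whenever they are strongly correlated. This step was suggested by the pendant-pair argument for minimum cuts [26].

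The hard form is a small random perturbation of $|x|^k$. A sketch sees too little of the random tensor to detect a correlation with it.

## 1.1 Roadmap

Section 2 constructs the basis and Section 3 proves the multilinear inequality. Section 4 gives the algorithm and Section 5 the matching lower bound. Section 6 proves the zero-one law. Section 7 treats moments of implicit vectors $Ax$.

# 2 A Basis Adapted to the Form

We write $|\cdot|$ for the Euclidean norm of a vector and the Frobenius norm of a tensor, and $\|\cdot\|_{S_q}$ for the Schatten norm. The letters $g,h,h'$ denote independent standard Gaussian vectors. Constants $c,C$, and those hidden in $\lesssim$, depend only on $k$ and $K$.

We use two standard facts about a seminorm of a centered Gaussian vector. Its moments increase with the covariance matrix, and its moments of any fixed orders are comparable.

Fix a $K$-subadditive form $f$ of degree $k$, and let $T$ be the symmetric $k$-linear form with $f(x)=T(x,\dots,x)$.

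**Fact 2.1.** *There is a seminorm $\|\cdot\|$ with $|T(x_1,\dots,x_k)|\lesssim\prod_i\|x_i\|$ and $\|x\|^k\le f(x)\lesssim\|x\|^k$.*

*Proof.* Let $\mathcal B=\{f\le1\}$. With independent random signs $\sigma_i$,
$$T(x_1,\dots,x_k)=\tfrac1{k!}E\big[\sigma_1\cdots\sigma_k\,f\big(\textstyle\sum_i\sigma_ix_i\big)\big].$$
By subadditivity $T$ is bounded by a constant on $\mathcal B^k$. By multilinearity the same bound holds on $(\operatorname{conv}\mathcal B)^k$. Let $\|\cdot\|$ be the gauge of $\operatorname{conv}\mathcal B$. □

The form depends only on $x$ modulo the kernel of this seminorm. Passing to the quotient can only decrease $n$, so we assume that $\|\cdot\|$ is a norm. For a positive semidefinite $\Sigma$, let $G_\Sigma\sim N(0,\Sigma)$ and $\ell(\Sigma)=(E\|G_\Sigma\|^k)^{1/k}$.

The next fact is a Gaussian version of the known cotype and smoothness properties of spaces with a separating polynomial [12].

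**Fact 2.4.** *For positive semidefinite $\Sigma,\Sigma_1,\Sigma_2,\dots$ and any $x$,*
$$\sum_i\ell(\Sigma_i)^k\le C_0\,\ell\Big(\sum_i\Sigma_i\Big)^k,\qquad Ef(G_{\Sigma+xx^T})\le Ef(G_\Sigma)+C\big(\ell(\Sigma)^{k-2}\|x\|^2+\|x\|^k\big).$$

*Proof.* Take independent $G_i\sim N(0,\Sigma_i)$ and independent uniform $k$-th roots of unity $\omega_i$. Extend $T$ to complex arguments. Only the diagonal terms survive averaging, so $E_\omega f(\sum_i\omega_iG_i)=\sum_if(G_i)$. For fixed $\omega$, the real and imaginary parts of $\sum_i\omega_iG_i$ are Gaussian with covariance at most $\sum_i\Sigma_i$. Fact 2.1 gives the first inequality.

For the second, expand $f(G_\Sigma+\gamma x)$ with $\gamma\sim N(0,1)$. The odd powers of $\gamma$ have mean zero. Bound the remaining terms by Fact 2.1. □

**Lemma 2.5.** *After a linear change of variables, the following hold.*

1. *$|x|\lesssim\sqrt n\,\|x\|$ for every $x$.*
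2. *$E\|Pg\|\lesssim(\operatorname{rank}P/n)^{1/k}$ for every orthogonal projection $P$.*

*Proof.* We maximize a determinant, as in Lewis' method [19], using a potential modeled on Pisier's renorming [24]. Let $c_0=1/(2C_0)$ and
$$\Phi(\Sigma)=\inf\Big\{Ef(G_{\Sigma+\sum_i\Sigma_i})-c_0\sum_i\ell(\Sigma_i)^k\Big\},$$
where the infimum is over finite, possibly empty, lists of positive semidefinite matrices.

By Fact 2.4 the expression in braces is at least $\frac12\ell(\Sigma+\sum_i\Sigma_i)^k$. Hence $\frac12\ell(\Sigma)^k\le\Phi(\Sigma)\lesssim\ell(\Sigma)^k$. Also, $\Phi$ is homogeneous of degree $k/2$, and
$$\Phi(\Sigma+\Sigma')\ge\Phi(\Sigma)+c_0\ell(\Sigma')^k, \tag{1}$$
$$\Phi(\Sigma+xx^T)\le\Phi(\Sigma)+C\big(\Phi(\Sigma)^{1-2/k}\|x\|^2+\|x\|^k\big). \tag{2}$$
For (1), append $\Sigma'$ to any list for $\Sigma+\Sigma'$. For (2), take a list within $\delta$ of optimal for $\Sigma$. It satisfies $\ell(\Sigma+\sum_i\Sigma_i)^k\le2(\Phi(\Sigma)+\delta)$. Apply Fact 2.4 and let $\delta\to0$.

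Being monotone and homogeneous, $\Phi$ is continuous on positive definite matrices. The set $\{\Phi\le1\}$ is bounded, so the determinant attains its maximum there. Change variables so that a maximizer is $I$. Then $\Phi(I)=1$, and $\Phi(\Sigma)\ge(\det\Sigma)^{k/2n}$ for all $\Sigma$.

By (2), $(1+t|x|^2)^{k/2n}\le1+C(t\|x\|^2+t^{k/2}\|x\|^k)$. Letting $t\to0$ gives the first claim. If $P$ has rank $r$, then (1) gives
$$1\ge\Phi(I-P/2)+c_0\ell(P/2)^k\ge2^{-rk/2n}+c_02^{-k/2}\ell(P)^k.$$
Thus $\ell(P)^k\lesssim r/n$, which gives the second claim. □

# 3 A Recursive Bound for Multilinear Forms

In this section constants depend only on $k$. Put $q=2k-1$ and $\eta=1/q$.

**Definition 3.1.** *A seminorm on $\mathbb R^n$ is* admissible *if $E\|Pg\|\le(\operatorname{rank}P/n)^{1/k}$ for every orthogonal projection $P$. Given admissible seminorms $\|\cdot\|_1,\dots,\|\cdot\|_j$ and a $j$-linear form $U$, let $\|U\|\in[0,\infty]$ be the least $M$ such that $|U(x_1,\dots,x_j)|\le M\prod_i\|x_i\|_i$ for all arguments.*

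**Fact 3.2.** *Let $\|\cdot\|$ be admissible. Then $x\mapsto\|Qx\|$ is admissible for every orthogonal projection $Q$. Moreover, $E\|Ag\|\lesssim n^{-\eta}\|A\|_{S_q}$ for every matrix $A$ with $n$ rows.*

*Proof.* The covariance of $QPg$ is at most the projection onto the range of $QP$. This proves the first claim.

The $i$-th singular value of $A$ is at most $\|A\|_{S_q}i^{-\eta}$. Group the singular values by indices in $[2^l,2^{l+1})$. Then $E\|Ag\|\le\|A\|_{S_q}\sum_{2^l\le n}2^{-l\eta}(2^l/n)^{1/k}$. The sum is $O(n^{-\eta})$ because $\eta<1/k$. □

We also need the noncommutative Khintchine inequality.

**Fact 3.3.** *(from [23]) Let $p\ge2$ and let $A$ be a centered Gaussian matrix. Then*
$$E\|A\|_{S_p}^p\lesssim_p\operatorname{tr}(EAA^T)^{p/2}+\operatorname{tr}(EA^TA)^{p/2}.$$
*In particular, if $EAA^T\preceq\sigma^2I$ and $EA^TA\preceq\sigma^2I$, then $E\|A\|_{S_p}^p\lesssim_p\sigma^{p-2}E|A|^2$.*

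We identify multilinear forms with tensors and call their arguments *modes*. For a mode $i$ of $U$, let $U_{(i)}$ be the matrix whose rows are indexed by mode $i$ and whose columns are indexed by all other modes. Put $\rho_i(U)=U_{(i)}U_{(i)}^T$, a matrix of trace $|U|^2$. Applying an orthogonal projection to another mode can only decrease $\rho_i(U)$.

**Definition 3.4.** *A tensor $U\in(\mathbb R^n)^{\otimes j}$ is* $r$-spread *if $\rho_i(U)\preceq(|U|^2/r)I$ for $i=1,\dots,j$. A* rooted *tensor $W\in\mathbb R^{n_0}\otimes(\mathbb R^n)^{\otimes j}$ has an extra mode $0$ of arbitrary dimension. It is $r$-spread if the same condition holds for $i=1,\dots,j$. We write $W(h)$ for the $j$-linear form obtained by substituting $h$ into mode $0$.*

## 3.1 Recursive Computations

Let $\psi_j(r)=r^{1/2}(n/r)^{j\eta}$. For $j\le k-1$ we have $j\eta<1/2$, so $\psi_j$ is increasing. We prove the following statement by induction.

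> **R($j$).** For all admissible seminorms, all $r>0$ and every $r$-spread rooted tensor $W$ with $j$ other modes, $E\|W(h)\|\gtrsim|W|\,\psi_j(r)$.

The first lemma passes from rooted tensors to ordinary ones.

**Lemma 3.5.** *Let $2\le j\le k$ and assume R($j-1$). Every $r$-spread $U\in(\mathbb R^n)^{\otimes j}$ satisfies*
$$|U|\lesssim\|U\|\sum_{l\ge0:\ r/4<4^l<2n}2^{-l}(4^l/n)^{(j-1)\eta+1/k}. \tag{3}$$
*If $j\le k-1$, then $\|U\|\gtrsim|U|\,\psi_j(r)$.*

*Proof.* Let $|U|=1$. Let $Q_i^l$ be the spectral projection of $\rho_i(U)$ onto eigenvalues at most $4^{-l}$, and let $P_i^l=Q_i^l-Q_i^{l+1}$. Then $\operatorname{rank}P_i^l\le4^{l+1}$, and $P_i^l=0$ unless $4^l>r/4$. Define
$$V_{l,a}=\big(Q_1^{l+1}\otimes\dots\otimes Q_{a-1}^{l+1}\otimes P_a^l\otimes Q_{a+1}^l\otimes\dots\otimes Q_j^l\big)U,\qquad w_{l,a}=|V_{l,a}|^2.$$

Let $l_0$ be the least integer with $4^{l_0}\ge2n$. Then $U$ is the orthogonal sum of the $V_{l,a}$ with $l<l_0$ and of $(\bigotimes_iQ_i^{l_0})U$. The last tensor has squared norm at most $n4^{-l_0}\le\frac12$. Hence $\sum_{l<l_0}\sum_aw_{l,a}\ge\frac12$.

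Fix $V=V_{l,a}$ with $w=w_{l,a}>0$, and regard mode $a$ as its root. Then $V$ is $w4^l$-spread. Compose the seminorm of each other mode with the projection applied to that mode. The new seminorms are admissible, and with respect to them $\|V(h)\|\le\|U\|\,\|P_a^lh\|_a$. By R($j-1$),
$$\|U\|(4^{l+1}/n)^{1/k}\ge E\|V(h)\|\gtrsim\sqrt w\,\psi_{j-1}(w4^l)\ge w\,\psi_{j-1}(4^l).$$
Solving for $w$ and summing gives (3).

Since $\eta<1/k$ and $4^l<2n$, the $l$-th term of (3) is $O(1/\psi_j(4^l))$. For $j\le k-1$ these bounds decrease geometrically, and their sum is $O(1/\psi_j(r))$. □

**Lemma 3.6.** *R($j$) holds for $1\le j\le k-1$.*

*Proof.* Let $|W|=1$ and $M=E\|W(h)\|$. We may assume $M<\infty$. Then $h\mapsto\|W(h)\|$ is a seminorm, so $(E\|W(h)\|^2)^{1/2}\lesssim M$.

For $j=1$, view $W$ as a matrix, so that $W(h)=\langle W^Th,\cdot\rangle$. We have $\|W\|_{S_q}^q\le r^{1-q/2}$. By Cauchy–Schwarz and Fact 3.2,
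$$1=E|W^Th|^2\le E\big[\|W(h)\|\,\|W^Th\|_1\big]\lesssim Mn^{-\eta}r^{\eta-1/2}=M/\psi_1(r).$$

Now let $j\ge2$ and assume R($j-1$). For a mode $i\ge1$, take the singular value decomposition of $W$ with modes $\{0,i\}$ on one side and the remaining modes on the other:
$$W=\sum_l\tau_l\,\alpha_l\otimes\beta_l,\qquad\tau_1\ge\tau_2\ge\cdots.$$
The $\alpha_l$ are orthonormal $n_0\times n$ matrices, the $\beta_l$ are orthonormal tensors, and
$$\sum_l\tau_l^2\alpha_l^T\alpha_l=\rho_i(W)\preceq I/r. \tag{4}$$
Let $p\le r$ be the number of indices with $\tau_l^2>1/r$, and let $W^{(i)}$ be the sum of those terms. Put $\delta=1/(8j)$.

*Case 1: $|W^{(i)}|^2\ge\delta$ for some $i$.* We merge mode $i$ into the root. Let $W'=\sum_{l\le p}e_l\otimes\tau_l\beta_l$, with root $\mathbb R^p$. Then $|W'|^2\ge\delta$, and $\rho_{i'}(W')\preceq\rho_{i'}(W)$ for each remaining mode $i'$. So $W'$ is $\delta r$-spread.

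Let $A(h)$ be the $n\times p$ matrix with columns $\alpha_l^Th$. Since $E[h\otimes\alpha_l^Th]=\alpha_l$, the form $W'(h')$ is the expectation over $h$ of $W(h)$ with $A(h)h'$ substituted into mode $i$. Therefore
$$E\|W'(h')\|\le E\big[\|W(h)\|\,\|A(h)h'\|_i\big]\lesssim n^{-\eta}M\big(E\|A(h)\|_{S_q}^q\big)^{1/q}.$$
Here $EA^TA=I_p$. By (4), $EAA^T=\sum_{l\le p}\alpha_l^T\alpha_l\preceq I$. Fact 3.3 gives $E\|A(h)\|_{S_q}^q\lesssim p\le r$. Applying R($j-1$) to $W'$,
$$M(r/n)^\eta\gtrsim\sqrt\delta\,\psi_{j-1}(\delta r)\gtrsim\psi_{j-1}(r).$$
This is the desired bound $M\gtrsim\psi_j(r)$.

*Case 2: $|W^{(i)}|^2<\delta$ for every $i$.* We show that a large part of $U=W(h)$ is spread. Let $B_i$ be the matrix $\big((W-W^{(i)})(h)\big)_{(i)}$. It is Gaussian, with $E|B_i|^2\le1$ and
$$EB_iB_i^T=\sum_{l>p}\tau_l^2\alpha_l^T\alpha_l\preceq I/r,\qquad EB_i^TB_i=\sum_{l>p}\tau_l^2\beta_l\beta_l^T\preceq I/r.$$
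By Fact 3.3, $E\|B_i\|_{S_4}^4\lesssim1/r$.

Let $L$ be a large constant, and let $\Pi_i$ be the spectral projection of $\rho_i(U)$ onto eigenvalues above $L/r$. Its rank is at most $r|U|^2/L$. Hence $|\Pi_iB_i|^2\le\sqrt{r/L}\,|U|\,\|B_i\|_{S_4}^2$. Since $E|U|^2=1$,
$$E|\Pi_iU_{(i)}|^2\le2\delta+2E|\Pi_iB_i|^2\le2\delta+C/\sqrt L.$$
Let $U'=\big(\bigotimes_i(I-\Pi_i)\big)U$. For large $L$ we get $E|U'|^2\ge1-j(2\delta+C/\sqrt L)\ge\frac12$. Also $E|U'|^4\le E|U|^4\le3$. By the Paley–Zygmund inequality, $|U'|^2\ge\frac14$ with probability at least $1/48$.

On that event $U'$ is $(r/4L)$-spread. Apply Lemma 3.5 to $U'$ with the admissible seminorms $x\mapsto\|(I-\Pi_i)x\|_i$. Its norm with respect to them is at most $\|U\|$. Thus $\|U\|\gtrsim\psi_j(r)$ on the event, and $M\gtrsim\psi_j(r)$. □

**Theorem 3.7.** *For $1\le j\le k$, any admissible seminorms and any $j$-linear form $U$,*
$$|U|^2\lesssim n^{-\min\{1,\,(j+1)/k\}}\,\|U\|^2.$$

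*Proof.* Let $j=1$ and $U=\langle u,\cdot\rangle$. Admissibility for a projection of rank one gives $\|u\|_1\lesssim n^{-1/k}|u|$. Combine this with $|u|^2\le\|U\|\,\|u\|_1$.

Let $j\ge2$. Put $\gamma=\min\{1,(j+1)/k\}$ and $e=2(j-1)\eta+2/k$. Since $2\eta>1/k$, we have $e>\gamma$. Every tensor is 1-spread, so (3) applies with $r=1$. As $\gamma\le1$, its $l$-th term is at most $n^{-\gamma/2}(4^l/n)^{(e-\gamma)/2}$. These bounds sum to $O(n^{-\gamma/2})$. □

# 4 A Generic Algorithm

Let $B$ be the linear map of Section 2: the quotient followed by the change of variables of Lemma 2.5. We regard $T$ as a form in $y=Bx$.

A Count-Sketch [11] with $s$ buckets uses a pairwise independent hash function $b:[n]\to[s]$ and 4-wise independent signs $\sigma_i$. It stores $\sum_{l:b(l)=t}\sigma_ly_l$ for each $t\in[s]$, and returns $\hat y_i=\sigma_i\sum_{l:b(l)=b(i)}\sigma_ly_l$. Then $E\hat y=y$, and for every $v$,
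$$\operatorname{Var}\langle v,\hat y\rangle=\frac1s\sum_{i\ne l}(v_i^2y_l^2+v_iv_ly_iy_l)\le\frac{2|v|^2|y|^2}s. \tag{5}$$

---

**Algorithm 4.1.** *Form Sketch$(f,\epsilon)$*

1. *Let $s=C\,(\epsilon^{-2/k}n^{1-1/k}+\epsilon^{-2}n^{1-2/k})$, rounded up to a power of two. If $s\ge n$, store $x$ and output $f(x)$.*
2. *Maintain $k$ independent Count-Sketches of $y=Bx$, each with $s$ buckets.*
3. *Let $\hat y^1,\dots,\hat y^k$ be their estimates. Output $T(\hat y^1,\dots,\hat y^k)$.*

---

**Theorem 4.2.** *For every $K$-subadditive form $f$ of degree $k$ and every $\epsilon\in(0,1/4]$, Algorithm 4.1 is an $\epsilon$-sketch of size $O_{k,K}(s^*(n,\epsilon))$. Suppose that the nonzero values of $f$ on streams of length at most $m$ lie in $[1/\Lambda,\Lambda]$. Then it can be implemented with $O_{k,K}(s^*\log(nm\Lambda/\epsilon))$ bits.*

*Proof.* The output $Y$ has mean $f(x)$, by independence and multilinearity. Write $\hat y^a=y+e_a$ and expand $Y$. Terms that involve different sets of errors are uncorrelated.

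Let $U_j=T(y,\dots,y,\cdot,\dots,\cdot)$, with $j$ free modes. By (5) each $e_a$ has covariance at most $(2|y|^2/s)I$. Hence
$$\operatorname{Var}Y\le\sum_{j=1}^k\binom kj|U_j|^2\Big(\frac{2|y|^2}s\Big)^j.$$
By Lemma 2.5, $|y|^2\lesssim n\|y\|^2$, and a constant multiple of $\|\cdot\|$ is admissible. By Fact 2.1, $\|U_j\|\lesssim\|y\|^{k-j}$. Theorem 3.7 now gives
$$\operatorname{Var}Y\lesssim f(x)^2\Big[\sum_{j=1}^{k-1}n^{-1/k}\Big(\frac{n^{1-1/k}}s\Big)^j+\frac{n^{k-1}}{s^k}\Big]. \tag{6}$$
Since $s\ge n^{1-1/k}$, the bracket is $O(n^{1-2/k}/s+n^{k-1}/s^k)$. For large $C$ this gives $\operatorname{Var}Y\le\epsilon^2f(x)^2/10$. Apply Chebyshev's inequality.

For the bit bound, the columns of $B$ have length $O(\sqrt n\,\Lambda^{1/k})$ by Lemma 2.5. Also $\|v\|\lesssim|v|$ for all $v$. So rounding the entries of $B$ to precision $1/\operatorname{poly}(nm\Lambda/\epsilon)$ changes the value of the form by at most $\epsilon/(10\Lambda)$. Run the algorithm with accuracy $\epsilon/2$, and replace outputs below $1/(2\Lambda)$ by zero. Each counter takes $O(\log(nm\Lambda/\epsilon))$ bits, and the seeds take $O(\log n)$ bits. □

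**Theorem 4.3.** *With two passes, $O_{k,K}(\epsilon^{-2/(k-1)}n^{1-1/(k-1)}+\epsilon^{-2}n^{1-2/k})$ linear measurements suffice.*

*Proof.* Compute $k-1$ Count-Sketches in the first pass. In the second, compute the single linear measurement $T(\hat y^1,\dots,\hat y^{k-1},y)$. Its variance obeys (6) without the last term. The remaining geometric sum is bounded by a constant times the sum of its end terms, $n^{1-2/k}/s+n^{k-2}/s^{k-1}$. □

# 5 A Matching Lower Bound

Throughout this section $n$ is large, $P_V$ is the orthogonal projection onto a subspace $V$, and TV is total variation distance. The forms $f$ considered here are convex and satisfy $0\le f(x)\le2|x|^k$. In particular, $f^{1/k}$ is a 2-Lipschitz seminorm.

**Definition 5.1.** *Distributions $\mu_+,\mu_-$ on $\mathbb R^n$ are* $(s,\epsilon)$-hard *for $f$ if the following hold for some $\theta\ge1$.*

1. *Under each distribution, $|x|\le n$ with probability $1-o(1)$.*
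2. *With probability at least $0.99$, $f(x)\ge(1+4\epsilon)\theta$ under $\mu_+$, and $f(x)\le\theta$ under $\mu_-$.*
3. *$\mathrm{TV}(P_V\mu_+,P_V\mu_-)\le0.05$ for every subspace $V$ of dimension at most $s$.*

Such a pair also defeats nonlinear algorithms. Reductions of this kind go back to Li, Nguyen and Woodruff [20]. The use of many players and Chang's lemma is due to Hosseini, Lovett and Yaroslavtsev [17]; see also Jiang, Liu and Yu [15]. We prove the version that we need.

**Lemma 5.2.** *Let $n^{-1/k}\le\epsilon\le1/4$, and suppose that $f$ has an $(s,\epsilon)$-hard pair. Then every $\epsilon$-sketch for $f$ has size greater than $s$. Every one-pass algorithm that outputs $(1\pm\epsilon)f(x)$ with probability $2/3$ on streams of length $\operatorname{poly}(n)$ uses at least $s/10-O(\log n)$ bits.*

*Proof.* Draw a uniform sign and then $x\sim\mu_\pm$. A correct sketch determines the sign with probability at least $0.65$. Fix its randomness and let $V$ be its row space. Condition 3 then proves the first claim.

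*The stream.* Let $R=n^2$, and let $a_1,\dots,a_R$ be independent with law $\nu=N(0,n^{18}I)$. Put $\zeta=g-\sum_ia_i$. The stream has $R+1$ blocks, which add the vectors $a_1,\dots,a_R$ and $n^6x+\zeta$, each rounded to integers.

With probability $1-o(1)$, the stream has polynomial length and its final vector is within distance $n^3$ of $n^6x$. So a correct algorithm with $S$ bits determines the sign with probability at least $0.65$. Fix its randomness.

Let $\pi$ be the sequence of memory states after the first $R$ blocks. Given $\pi$, the $a_i$ are independent of each other and of $x$, and $a_i$ has law $\nu$ conditioned on a set $\mathcal A_i$. Put $H=\ln(100R\,2^S)$. Except with probability $0.01+o(1)$ over $\pi$, we have $\nu(\mathcal A_i)\ge e^{-H}$ for all $i$, and $P(|\zeta|>n^{13}\mid\pi)=o(1)$. Fix such a $\pi$.

*The large Fourier coefficients lie near a small subspace.* Let $\varphi_i(\xi)=E[e^{\mathrm i\langle\xi,a_i\rangle}\mid\pi]$ and
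$$\Xi=\Big\{\xi:\ \frac1R\sum_i|\varphi_i(\xi)|^2\ge\frac12\Big\}.$$
Choose a maximal sequence $\xi_1,\dots,\xi_p\in\Xi$ in which each vector is at distance at least $n^{-8}$ from the span of the previous ones. Let $V$ be their span. Then $p\le n$, and every point of $\Xi$ is within $n^{-8}$ of $V$.

For a fixed $i$, let $u_l(a)=\frac12\operatorname{Re}\big(\overline{\varphi_i(\xi_l)}e^{\mathrm i\langle\xi_l,a\rangle}\big)$. Every nontrivial combination of the $\xi_l$ with coefficients in $\{0,\pm1\}$ has length at least $n^{-8}$. Hence
$$E_\nu\prod_l(1+u_l)\le1+(3/2)^ne^{-n^2/2}\le2.$$
Conditioned on $\mathcal A_i$, this expectation is at most $2e^H$. Jensen's inequality and the bound $\ln(1+u)\ge u-u^2$ for $|u|\le\frac12$ give $\frac14\sum_l|\varphi_i(\xi_l)|^2\le H+1$. Averaging over $i$ yields $p\le8(H+1)$. If $S<s/10-C\log n$, then $\dim V\le s$.

*The last block hides everything orthogonal to $V$.* Let $F$ be the density of $\zeta$ given $\pi$. Outside $\Xi$, the inequality of arithmetic and geometric means gives $|\hat F(\xi)|\le2^{-R/2}e^{-|\xi|^2/2}$.

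Fix $u\perp V$ with $|u|\le n^7$. Then $|\langle\xi,u\rangle|\le1/n$ on $\Xi$. Let $\kappa$ be a fixed Schwartz function on $\mathbb R$ whose Fourier transform equals 1 on $[-1,1]$, and put
$$F_0=\int\kappa(t)\,F(\cdot-tnu)\,dt.$$
The transforms of $F$ and $F_0$ agree on $\Xi$, so $\|F-F_0\|_\infty=O(2^{-R/2})$. Both functions have $L_1$ mass $o(1)$ outside the ball of radius $2n^{13}$, and this ball has volume $e^{O(n\log n)}$. Hence $\|F-F_0\|_1=o(1)$.

Moreover, $\|F_0-F_0(\cdot-u)\|_1\le\|\kappa'\|_1/n$. Therefore $\|F-F(\cdot-u)\|_1=o(1)$, uniformly in $u$.

It follows that, given $\pi$, the law of $n^6x+\zeta$ is within $o(1)$ of that of $n^6P_Vx+\zeta$. By condition 3, its laws under the two signs are within $0.05+o(1)$. The output depends only on $\pi$ and this vector. So the success probability is below $0.54$, a contradiction. □

**Lemma 5.3.** *Let $n^{-1/k}\le\epsilon\le\epsilon_0(k)$. There is a convex form of degree $k$ with $\frac12|x|^k\le f(x)\le2|x|^k$ that has an $(s,\epsilon)$-hard pair for $s=c\min\{n,\epsilon^{-2/k}n^{1-1/k}\}$.*

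*Proof.* Assume $n=kd$; at most $k-1$ extra coordinates can be set to zero in the distributions. Write $x=(x_1,\dots,x_k)$ with $x_i\in\mathbb R^d$. Let $Z\in(\mathbb R^d)^{\otimes k}$ have independent $N(0,1)$ entries, and set
$$f(x)=|x|^k+c_1d^{-1/2}Z(x_1,\dots,x_k).$$
By a standard net argument, with probability $1-o(1)$ we have $|Z(v_1,\dots,v_k)|\le C\sqrt d$ for all unit vectors. The Hessian of $|x|^k$ is at least $k|x|^{k-2}I$. So for small $c_1$ the form $f$ is convex and lies between $\frac12|x|^k$ and $2|x|^k$.

Let $\lambda=C_1\epsilon\le1/2$. Under $\mu_\pm$, the vectors $x_1,\dots,x_{k-1}$ are independent and uniform on the sphere of radius $\sqrt d$, and
$$x_k=\pm\lambda z+g,\qquad z=d^{-(k-1)/2}Z(x_1,\dots,x_{k-1},\cdot).$$
Condition 1 follows from the bound on $Z$.

Over the choice of $Z$, the vector $z$ is standard Gaussian. Hence with probability $0.999$, for both signs,
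$$f(x)=d^{k/2}\big((k+\lambda^2)^{k/2}\pm c_1\lambda+O(d^{-1/2})\big).$$
For large $C_1$, Markov's inequality shows that condition 2 holds for at least 90% of the tensors $Z$.

It remains to prove condition 3. Let $\Delta(Z)$ be the TV distance between the laws, under $\mu_+$ and $\mu_-$, of the first $s$ coordinates of all $k$ blocks.

*The mean of $\Delta$.* Let $u_i$ be the first $s$ coordinates of $x_i$, for $i<k$. Their law depends on neither the sign nor $Z$. With probability at least $0.995$ all $|u_i|^2\le200ks$; fix such values.

Let $p_\pm$ be the conditional density of the first $s$ coordinates of $x_k$, and let $p_0$ be the density of $N(0,(1+\lambda^2)I_s)$. Let $(x_i)_{i<k}$ and $(x_i')_{i<k}$ be two independent completions of the $u_i$, and put
$$t=\prod_{i<k}\frac{\langle x_i,x_i'\rangle}d,\qquad r=\frac{\lambda^2t}{1+\lambda^2}.$$
Over $Z$, the pairs $(z_l,z'_l)$ are independent pairs of standard Gaussians with correlation $t$. Let $\phi_r$ be the centered bivariate normal density with variances $1+\lambda^2$ and correlation $r$, and let $\phi$ be its marginal. Direct integration gives $\int\phi_r(w,w)/\phi(w)\,dw=1/(1-r)$. Therefore
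$$E_Z\int\frac{p_\pm^2}{p_0}=E(1-r)^{-s}\le E\,e^{2\lambda^2s|t|}.$$

Write $\langle x_i,x_i'\rangle=|u_i|^2+\xi_i$. The $\xi_i$ are independent. Each is the inner product of two independent uniform points on a sphere of radius at most $\sqrt d$ in dimension $d-s\ge d/2$. So $Ee^{\xi_i^2/(Cd)}\le2$.

Every factor of $t$ has absolute value at most 1, and $k-1\ge2$. Bounding $|t|$ by the $(k-1)$-th power of its largest factor gives $|t|\le C(s/d)^{k-1}+4\sum_i\xi_i^2/d^2$. For $s\le cd$ it follows that
$$E_Z\int\frac{p_\pm^2}{p_0}\le\exp\big(C\lambda^2s^k/d^{k-1}+Cs/d\big).$$
For small $c$ this is at most $1+10^{-4}$. Since $\mathrm{TV}\le\frac12\sqrt{\chi^2}$, we conclude that $E\Delta(Z)\le0.015$.

*All subspaces at once.* For tensors $Z,Z'$, use the same $x_1,\dots,x_{k-1}$ in both experiments. Then $E|z-z'|^2=d^{-(k-1)}|Z-Z'|^2$. Unit-covariance Gaussians with means $v,v'$ are at TV distance at most $|v-v'|/2$. So $\Delta$ is $d^{-(k-1)/2}$-Lipschitz in $Z$. Gaussian concentration gives
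$$P(\Delta(Z)>0.025)\le\exp(-\Omega(d^{k-1})).$$

The same bound holds for $Z\circ O=Z(O_1\cdot,\dots,O_k\cdot)$, for any fixed orthogonal matrices $O_i$. These tuples have a $(1/d)$-net in operator norm of size $\exp(O(d^2\log d))$. When $|Z|\le2d^{k/2}$, moving to the nearest net point changes $\Delta(Z\circ O)$ by $O(d^{-1/2})$. Since $k\ge4$, a union bound shows that with probability $1-o(1)$, $\Delta(Z\circ O)\le0.03$ for all $O$.

Finally, a subspace $V$ of dimension at most $s$ lies in $V_1\oplus\dots\oplus V_k$ for some $s$-dimensional $V_i\subseteq\mathbb R^d$. Choose $O_i$ mapping the first $s$ coordinates onto $V_i$. By rotation invariance, $\mathrm{TV}(P_V\mu_+,P_V\mu_-)\le\Delta(Z\circ O)$. Thus some $Z$ satisfies all requirements. □

The other term of $s^*$ is already forced by $F_k$, as shown by Li and Woodruff [21]. We include the short argument.

**Fact 5.4.** *For $n^{-1/k}\le\epsilon\le\epsilon_0(k)$, the form $F_k$ has an $(s,\epsilon)$-hard pair with $s=c\,\epsilon^{-2}n^{1-2/k}$.*

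*Proof.* Let $x=g+(1\pm C\epsilon)n^{1/k}e_J$, with $J$ uniform in $[n]$. With probability $0.99$,
$$F_k(x)=n\big(Eg_1^k+(1\pm C\epsilon)^k+O(n^{-1/k})\big).$$
This gives condition 2 for large $C$, and condition 1 is clear. For $\dim V\le s$, the TV distance is at most $C\epsilon n^{1/k}E|P_Ve_J|\le C\epsilon n^{1/k}\sqrt{s/n}$. □

**Theorem 5.5.** *For every even $k\ge4$, all large $n$ and all $\epsilon\le\epsilon_0(k)$, there is a convex form of degree $k$ in $n$ variables for which every $\epsilon$-sketch has size $\Omega_k(s^*(n,\epsilon))$. Every one-pass $(1\pm\epsilon)$-approximation algorithm for it uses $\Omega_k(s^*(n,\epsilon))$ bits, on streams of length $\operatorname{poly}(n)$.*

*Proof.* For $\epsilon\ge n^{-1/k}$, apply Lemma 5.2 to the stronger of Lemma 5.3 and Fact 5.4. At $\epsilon=n^{-1/k}$ the bound is already $\Omega(n)$, and smaller $\epsilon$ is only harder. □

Both hard forms have $\Lambda=\operatorname{poly}(nm)$. So Theorem 4.2 is also optimal in bits, up to one logarithmic factor.

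# 6 A Zero-One Law for Forms

Call a family of forms *closed* if, together with $f$ and $f'$, it contains $f(Ax)$ for every real matrix $A$, and the direct sum $f(x)+f'(x')$.

**Theorem 6.1.** *Let $\mathcal F$ be a closed family of nonnegative forms of even degree $k\ge4$.*

1. *If all members are $K$-subadditive for a common $K$, then for fixed $\epsilon$ every member in $n$ variables has an $\epsilon$-sketch of size $O(n^{1-1/k})$.*
2. *Otherwise, for every $\alpha\ge1$ and every even $n$, some member in $n$ variables needs $\Omega(n)$ measurements to be approximated within a factor $\alpha$. It also needs $\Omega(n)$ bits with any constant number of passes, even without deletions.*

*Proof.* The first part is Theorem 4.2. For the second, let $N=n/2$. Choose $f\in\mathcal F$ and $u,v$ with $f(u+v)>C\alpha^2N(f(u)+f(v))$. The form
$$F=\sum_{i\le N}f(x_{i,1}u+x_{i,2}v)$$
belongs to $\mathcal F$.

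Let Alice insert her set into the coordinates $x_{i,1}$, and Bob his into the coordinates $x_{i,2}$. If the sets are disjoint, then $F\le N(f(u)+f(v))$. Otherwise $F\ge f(u+v)$. The bit bound follows from the $\Omega(N)$ randomized communication complexity of set disjointness.

For sketches, define two distributions. Under $\mu_0$, a uniformly chosen coordinate of each pair receives an independent $N(0,1)$ value and the other is zero. Under $\mu_1$, we also set the unused coordinate of a uniformly chosen pair $J$ to 1.

Under $\mu_0$, Markov's inequality gives $F\lesssim N(f(u)+f(v))$ with probability $0.99$. Under $\mu_1$, the $J$-th term is a nonnegative polynomial of degree at most $k$ in one Gaussian variable, with value $f(u+v)$ at 1. By compactness of the normalized polynomials of degree at most $k$, it is $\Omega_k(f(u+v))$ with probability $0.99$. So an $\alpha$-approximation distinguishes the two distributions.

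Fix a sketch matrix with $s$ rows. Let $c_i$ and $c_i'$ be its columns at the used and unused coordinates of pair $i$. For a vector $w$, let
$$\tau(w)=\min\Big\{|t|^2:\ \sum_{i\ne J}t_ic_i=w\Big\}\in[0,\infty].$$
Given $J$ and the choice of coordinates, the two laws of the sketch are at TV distance at most $\min\{1,\sqrt{\tau(c_J')}\}$.

By symmetry, $\tau(c_J')$ has the same law as $\tau(c_J)$. The leverage score of $c_J$ among $c_1,\dots,c_N$ equals $\tau(c_J)/(1+\tau(c_J))$, and the leverage scores sum to at most $s$. Since $\min\{1,\tau\}\le2\tau/(1+\tau)$, the TV distance is at most $\sqrt{2s/N}$. Hence $s=\Omega(N)$. □

# 7 Approximating Large Moments of Implicit Vectors

We return to the viewpoint of [9], where a moment is the $L_1$ norm of an implicit vector. Let that vector have entries $|(Ax)_i|^k$, for a fixed $N\times n$ matrix $A$. In this section $k>2$ is any real number.

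Sketching $Ax$ directly costs about $N^{1-2/k}$. Sampling rows by Lewis weights first reduces $N$ to about $n^{k/2}$, which gives nothing for $k\ge4$. We show that the number of rows does not matter.

**Theorem 7.1.** *For every matrix $A$ with $n$ columns, $f(x)=\|Ax\|_k^k$ has an $\epsilon$-sketch of size $n^{1-2/k}\operatorname{poly}(\epsilon^{-1}\log n)$.*

*Proof.* We may assume that $A$ has rank $n$ and that $\epsilon\le1/2$. By Lewis' theorem [19], there are a change of variables $y=Bx$, a probability distribution $\pi$ on the rows, and vectors $u_i$ such that
$$|u_i|^2=n,\qquad E_{i\sim\pi}u_iu_i^T=I,\qquad f(x)=E_{i\sim\pi}|z_i|^k,\quad\text{where }z_i=\langle u_i,y\rangle.$$
Write $f=f(x)$. Since $E_\pi z_i^2=|y|^2$, we have $|y|^k\le f$. We maintain three independent sketches.

1. An $F_2$ sketch [3] of $y$. With probability $0.99$ it gives a number $\lambda$ between $n^{1/k}|y|$ and $2n^{1/k}|y|$. Then $\lambda^k\lesssim nf$.
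2. An $F_k$ sketch of $(z_{i_1},\dots,z_{i_R})$, where $R=\lceil n/\epsilon^2\rceil$ and the indices are sampled independently from $\pi$. By [4, 18], size $R^{1-2/k}\operatorname{poly}(\epsilon^{-1}\log R)$ suffices to get $\hat F=(1\pm\epsilon)\sum_l|z_{i_l}|^k$ with probability $0.99$.
3. An odd number $t=\Theta(\log(n/\epsilon))$ of Count-Sketches of $y$, each with at least $32\epsilon^{-2}n^{1-2/k}$ buckets. Let $\hat z_i$ be the median of their estimates of $\langle u_i,y\rangle$.

Let $\chi(z)=\max\{|z|^k-\lambda^k,0\}$. We output
$$Y=\frac{\hat F}R-\frac1R\sum_l\chi(\hat z_{i_l})+E_{i\sim\pi}\chi(\hat z_i).$$

First replace $\hat F$ and all $\hat z_i$ by their exact values. Then $Y$ becomes
$$\frac1R\sum_l\min\{|z_{i_l}|,\lambda\}^k+E_\pi\chi(z_i).$$
This has mean $f$ and variance at most $\lambda^kf/R\lesssim\epsilon^2f^2$. The sample mean of $|z_{i_l}|^k$ is $O(f)$ with probability $0.99$, so using $\hat F$ adds an error of $O(\epsilon f)$.

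It remains to account for $e_i=\hat z_i-z_i$. By (5), one Count-Sketch errs by more than $a\epsilon\lambda$ with probability at most $1/(16a^2)$. Hence $P(|e_i|>a\epsilon\lambda)\le(2a)^{-t}$ for all $a\ge1$.

If $|e_i|\le\epsilon\lambda$, then $\chi(\hat z_i)\ne\chi(z_i)$ requires $|z_i|\ge\lambda/2$, and so $|\chi(\hat z_i)-\chi(z_i)|\lesssim\epsilon|z_i|^k$. In all cases the difference is $O(|z_i|^k+|e_i|^k)$. Choosing $t\ge2k$ with $2^{-t}\le\epsilon/n$, we get
$$E|\chi(\hat z_i)-\chi(z_i)|\lesssim\epsilon|z_i|^k+2^{-t}(|z_i|^k+\lambda^k)\lesssim\epsilon(|z_i|^k+f).$$
Averaged over $\pi$, or over the sample, this is $O(\epsilon f)$. No union bound over the rows is needed.

By Markov's and Chebyshev's inequalities, $Y=(1\pm O(\epsilon))f$ with probability at least $2/3$. Rescale $\epsilon$. □

The case $A=I$ shows that the exponent is optimal [21].
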